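\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
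\newcommand{\ff}{\mathfrak f}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}

\title[Brauer groups in families and the Tate conjecture]{Brauer groups in families and the Tate conjecture for divisors over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in a projective family in characteristic $p$, the Brauer classes on the total space which vanish on one closed fibre have bounded order on the geometric generic fibre. The closed fibre may be arbitrarily singular. It follows that a variety over a global function field satisfies the Tate conjecture for divisors as soon as the components of one special fibre of a regular model do. In particular, the conjecture holds whenever there is a place of totally degenerate reduction. We also prove the crystalline variational Tate conjecture for divisors with $\Q_p$-coefficients for algebraic families over finite fields. Lazda and P\'al showed that this statement is false over $k[[t]]$.
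\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The Tate conjecture for divisors predicts that, on a smooth projective variety over a finitely generated field, every Galois invariant class in $H^2(\Q_\ell(1))$ is a $\Q_\ell$-linear combination of Chern classes of line bundles. A natural approach is to spread the variety out to a family, find a fibre on which the conjecture is known, and deform line bundles from that fibre to the generic one. For smooth families in characteristic zero this works. The monodromy invariant classes form a rational Hodge structure, and the Lefschetz $(1,1)$ theorem does the rest.

In characteristic $p$ the substitute for the Lefschetz $(1,1)$ theorem is Morrow's crystalline variational Tate conjecture for divisors \cite[Theorem 1.4]{Mor}, which Lazda and P\'al extended to semistable families \cite{LP}. These theorems lift line bundles with \emph{rational} coefficients. A Tate class, however, specialises at best to a line bundle with $\Q_p$-coefficients. The difference is serious: both theorems are proved over a power series ring, and Lazda and P\'al showed that with $\Q_p$-coefficients the statement over $k[[t]]$ is false, even for a product of two elliptic curves \cite[\S6]{LP}.

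Earlier applications to the Tate conjecture avoid this problem by choosing a sufficiently general fibre. This is how de Jong and Morrow reduce the conjecture over finite fields to the case of surfaces \cite{Mor}. It is also how Ambrosi \cite{Amb} passes from the closed fibres to the generic fibre when the ground field is infinite and finitely generated, and how Li and Qin \cite[Theorem 1.8]{LQ} obtain a Lefschetz theorem for Brauer groups over such fields. These results say nothing about a \emph{given} fibre, such as a Fermat surface or a union of planes. Yet it is on fibres of this kind that the conjecture is known.

In this article we treat an arbitrary fibre. The obstruction to the Tate conjecture lies in the Brauer group, and our main result concerns that group, including its $p$-primary part.

\begin{theoremu}[\ref{brauer}]
Let $X\rightarrow S$ be a morphism of integral projective varieties over an algebraically closed field of characteristic $p$, with smooth geometric generic fibre $X_{\bar\eta}$. Let $s\in S$ be any closed point. There is an integer $N\geq1$ such that, for all $\beta\in\Br(X)$,
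\[ \beta|_{X_s}=0\quad\Longrightarrow\quad N\beta|_{X_{\bar\eta}}=0. \]
\end{theoremu}

This makes the specialisation argument work in characteristic $p$, even from a degenerate fibre.

\begin{theoremu}[\ref{tate}]
Let $\cX\rightarrow S$ be a projective morphism of smooth, geometrically connected varieties over a finite field, with smooth, geometrically connected generic fibre $X$. Suppose that one closed fibre is the image of a smooth projective variety, possibly disconnected, which satisfies the Tate conjecture for divisors. Then $X$ satisfies the Tate conjecture for divisors.
\end{theoremu}

For abelian schemes this gives a new deduction of the theorem of Zarhin and Mori \cite{Zar,MB} from Tate's theorem over finite fields \cite{Tat66}. The proof uses neither a group law nor a Kuga--Satake construction, so it applies whatever the Hodge numbers are. For example, the Tate conjecture for divisors holds for every variety over a global function field with a place of totally degenerate reduction, and for every surface over $\mathbb F_q(t)$ congruent modulo $t$ to a smooth Fermat surface.

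We also find that the failure observed by Lazda and P\'al disappears when the class is horizontal over an algebraic base.

\begin{theoremu}[\ref{qp}]
Let $\cX\rightarrow S$ be as above and smooth, let $s\in S$ be a closed point, and let $L\in\Pic(\cX_s)_{\Q_p}$. Then $c_1(L)$ comes from $\Pic(\cX)_{\Q_p}$ if and only if it extends to a horizontal section of the relative crystalline cohomology over $S$.
\end{theoremu}

There is a semistable version for classes on a projective total space, Theorem \ref{qpss}. We do not prove the Tate conjecture for arbitrary surfaces over finite fields, and we have no results in higher codimension.

The proof is a Diophantine one. Suppose that $S$ is a curve. A Brauer class which vanishes on $X_s$ has a twisted line bundle there. By the pigeonhole principle we may concentrate on classes for which this bundle has very small Chern class. A Frobenius pull-back then extends it to a large thickening of $X_s$ while keeping it small. On the other hand, Frobenius direct images provide twisted vector bundles on $X$ whose numerical invariants, divided by the rank, are bounded independently of the Brauer class. The small line bundle gives these bundles many approximate sections along a fixed family of curves. A height inequality turns the approximate sections into exact ones, and exact sections split the Brauer class.

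Several ingredients are borrowed. The use of twisted sheaves to study Brauer groups follows de Jong and Lieblich \cite{Lie}. Frobenius is used to make error terms negligible in the manner of Langer \cite{Lan}, and sections are extended from thick subvarieties as in Grothendieck's Lefschetz theory. Playing divisibility at one place against a global degree is the basic idea of the slope method \cite{Bos}. A connection between Seshadri constants and approximation appears in \cite{MR}.

The article is organised as follows. In \S\ref{prelim} we fix our conventions on twisted sheaves. In \S\ref{frob} we study their Frobenius direct images and give the splitting criterion, and in \S\ref{height} we prove the height inequality. The theorem on Brauer groups is deduced in \S\ref{var}. We apply it to the Tate conjecture in \S\ref{glob} and to $\Q_p$-coefficients in \S\ref{padic}. Examples are given in \S\ref{examples}.

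\subsection*{Notation and conventions}

All schemes have characteristic $p>0$. For any scheme $Y$ we put $\Br(Y)=H^2_{\text{\'et}}(Y,\Gm)$. If $Y$ is regular and integral, this group injects into the Brauer group of the function field. Restriction along a field extension of degree $n$ has kernel killed by $n$. See \cite{CTS} for these facts.

The prime $\ell$ may equal $p$ unless we say otherwise. We write $T_\ell$ for the Tate module of an abelian group, which is always torsion free, and $V_\ell=T_\ell\otimes\Q$. We write $H^2(Y,\Q_\ell(1))$ for the continuous flat cohomology of $(\mu_{\ell^n})_n$, tensored with $\Q$. The Kummer sequence gives a surjection
\[ H^2(Y,\Q_\ell(1))\rightarrow V_\ell\Br(Y) \]
which kills Chern classes. Its kernel is $\NS(Y)_{\Q_\ell}$ if $Y$ is smooth and projective over an algebraically closed field, and $\Pic(Y)_{\Q_\ell}$ if $Y$ is projective over a finite field.

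The ground field $k$ is algebraically closed in \S\S\ref{prelim}--\ref{var} and finite afterwards. A \emph{cover} of a curve is a finite surjective morphism, possibly inseparable, from a smooth, projective, connected curve.

\section{Preliminaries on twisted sheaves}\label{prelim}

This section collects standard facts, for which we refer to \cite{Lie} and \cite{CTS}. Let $X$ be a smooth, projective, connected variety over $k$, and put $A=\varinjlim_n H^2_{\mathrm{fppf}}(X,\mu_n)$. There is an exact sequence
\[ 0\rightarrow \NS(X)\otimes\Q/\Z\rightarrow A\rightarrow \Br(X)\rightarrow 0. \]
Represent $a\in A$ by a $\mu_n$-gerbe. For an $X$-scheme $Y$, an \emph{$a$-twisted sheaf} on $Y$ is a quasi-coherent sheaf of weight one on the pull-back of this gerbe to $Y$.

\begin{enumerate}
\item Twists add under tensor product and change sign under duality. There is an $a$-twisted line bundle on $Y$ if and only if $a$ vanishes in $\Br(Y)$. By Gabber's theorem \cite[Theorem 4.2.1]{CTS} there is always an $a$-twisted vector bundle of positive rank on $X$.

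\item If $\cV$ is an $a$-twisted vector bundle, then $\cV^{\otimes n}$ is an ordinary one. We define $\ch(\cV)$, modulo numerical equivalence, as the $n$th root of $\ch(\cV^{\otimes n})$ whose constant term is the rank of $\cV$. It has the usual formal properties and does not depend on the choice of gerbe. In particular, twisted bundles on curves have rational degrees.

\item We call a twisted vector bundle on $X$ \emph{nef} if, on every smooth projective curve mapping to $X$, its quotient bundles have non-negative degree. The curve may be defined over any algebraically closed extension of $k$. Nefness passes to quotients and extensions, and holds if $\cV^{\otimes n}$ is globally generated.

\item Let $q$ be a power of $p$, and let $\Phi:X\rightarrow X$ be the absolute $q$-power Frobenius. Then $\Phi^*a=qa$. Thus $\Phi^*$ takes $a$-twisted sheaves to $qa$-twisted sheaves, and $\Phi_*$ goes in the opposite direction. Both preserve vector bundles, as $\Phi$ is finite and flat. Pull-back multiplies $\ch_i$ by $q^i$, and $\cV$ is nef if $\Phi^*\cV$ is.
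\end{enumerate}

We need one fact about the $p$-primary part of $A$.

\begin{lemma}\label{cofinite}
Let $G$ be a subgroup of $A[p^\infty]$. For $c$ large, $p^cG$ is a finite direct sum of copies of $\Q_p/\Z_p$.
\end{lemma}

\begin{proof}
The group $\Br(X)[p^\infty]$ is the direct sum of a group of finite exponent and finitely many copies of $\Q_p/\Z_p$. This follows from \cite[Proposition II.5.9]{Ill}, and a full proof is given in Petrov's appendix to \cite{Sko}. The same is therefore true of $A[p^\infty]$. So $p^cG$ embeds in some $(\Q_p/\Z_p)^n$ for $c$ large, and is then the sum of a divisible group and a finite group. Now increase $c$.
\end{proof}

\section{Frobenius direct images and a splitting criterion}\label{frob}

The following data are fixed in this section and the next. Let $f:X\rightarrow B$ be a morphism from a smooth, projective, connected variety onto a smooth projective curve. Assume that the generic fibre is smooth and geometrically connected, of dimension $d\geq2$. Let $b\in B$ be a closed point, and write $X_{Mb}$ for the inverse image of the divisor $Mb$. Let $H=\cO(1)$ be a very ample line bundle on $X$.

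Let $T\subset X$ be the intersection of $d-1$ general hyperplane sections. It is a smooth, connected surface, flat over $B$, with smooth, geometrically connected generic fibre. Let $\Omega$ be an algebraic closure of $F=k(B)$, and put $\Gamma=T_\Omega\subset X_\Omega$. A \emph{constant} is a positive number depending only on these data.

\begin{definition}
A twisted line bundle $\cL$ on $X_{Mb}$ is \emph{small} if both classes $\frac1{10}H\pm c_1(\cL)$ are nef on $X_b$.
\end{definition}

Now take $a'\in A$ and an $a'$-twisted vector bundle $\cE$ on $X$ of rank $r>0$. Let $q$ be a power of $p$, and let $a\in A$ satisfy $qa=a'$. Put $m=\lfloor q/5\rfloor$ and
\[ \cW^+=\Phi_*(\cE^\vee(m)),\qquad \cW^-=\Phi_*(\cE(m)). \]
These are twisted by $-a$ and $a$ respectively, and have rank $R=rq^{d+1}$. The phrase `$q$ large' will mean that $q$ exceeds a bound depending on $\cE$, but not on $a$ or on any later choice. Replacing $(a,\cE)$ by $(-a,\cE^\vee)$ exchanges the two bundles, so in the next two lemmas it is enough to treat $\cW=\cW^+$.

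The first lemma says that the dependence on $a'$ disappears as $q$ grows.

\begin{lemma}\label{bounded}
Fix a norm on $\NS(X)_\R$. There is an integer constant $c$ such that, for $q$ large:
\begin{enumerate}
\item $|c_1(\cW^\pm)|\leq cR$ and $|\ch_2(\cW^\pm)\cdot T|\leq cR$;
\item $\cW^\pm(c)$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the canonical filtration of $\Phi^*\Phi_*$, as in \cite{Sun}. The scheme $X\times_{\Phi,X,\Phi}X$ is locally the spectrum of $\cO_X[z_0,\dots,z_d]/(z_0^q,\dots,z_d^q)$. Filtering by powers of the ideal of the diagonal gives a filtration of $\Phi^*\cW$ with graded pieces
\[ \cE^\vee(m)\otimes S_i,\qquad 0\leq i\leq(d+1)(q-1). \]
Here $\bigoplus_iS_i$ is the quotient of $\mathrm{Sym}\,\Omega^1_X$ by the ideal generated by the $q$th powers of local $1$-forms. If $x_0,\dots,x_d$ are the Chern roots of $\Omega^1_X$, it follows that
\[ \frac{\ch(\cW)}{R}=\Big(\sum_i\frac{\ch_i(\cE^\vee)}{rq^i}\Big)\,e^{mH/q}\,\prod_{j=0}^d\Big(\frac1q\sum_{i=0}^{q-1}e^{ix_j/q}\Big). \]
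As $q\rightarrow\infty$ this tends to $e^{H/5}\prod_j(e^{x_j}-1)/x_j$, which is independent of $\cE$. This proves (1).

Choose $c'\geq0$ such that $\Omega^1_X(c')$ is globally generated, and take $c\geq(d+1)c'$. Then each $S_i(cq)$ is globally generated. So the graded pieces of $\Phi^*(\cW(c))$ are quotients of direct sums of copies of $\cE^\vee(m)$. The latter is nef for $q$ large, which proves (2).
\end{proof}

\begin{lemma}\label{sections}
Let $q$ be large, let $M\geq1$, and let $\cL$ be a small $a$-twisted line bundle on $X_{Mb}$. Then $\cL^{\pm1}\otimes\cW^\pm$ has at least $R/(20^dd!)$ sections on $T_{Mb}$ whose restrictions to $T_b$ are linearly independent.
\end{lemma}

\begin{proof}
We have $\Phi^{-1}(X_b)=X_{qb}$. Hence the cohomology of $\cL\otimes\cW(-j)$ on $X_b$ is that of $\Phi^*\cL\otimes\cE^\vee(m-jq)$ on $X_{qb}$. The latter sheaf has a filtration with $q$ graded pieces, each isomorphic to $\cG(m-jq)$, where $\cG=(\Phi^*\cL\otimes\cE^\vee)|_{X_b}$.

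Recall Fujita's vanishing theorem \cite{Fuj}: for a coherent sheaf $\mathcal F$ on $X_b$ there is an $n_0$ such that $H^i(X_b,\mathcal F(n)\otimes\mathcal N)=0$ for all $i>0$, all $n\geq n_0$ and all nef line bundles $\mathcal N$. If any $\cL$ exists, then $a'$ vanishes in $\Br(X_b)$. We may therefore fix an $a'$-twisted line bundle $\cL_0$ on $X_b$, independently of $q$ and $a$. Then $\cG$ is the product of the fixed bundle $\cL_0\otimes\cE^\vee$ and a line bundle of class $qc_1(\cL)-c_1(\cL_0)$.

Put $l=\lfloor q/20\rfloor$. Both $m-l-q/10$ and $q-m-q/10$ tend to infinity with $q$. Since $\cL$ is small, Fujita's theorem gives the following for $q$ large.
\begin{itemize}
\item The bundle $\cG(m-l)$ is $0$-regular. In particular it is globally generated, and $H^1(X_b,\cG(m))=0$.
\item We have $H^i(X_b,\cG(m-jq))=0$ for $i<d$ and $j\geq1$. Here we use Serre duality on the Gorenstein scheme $X_b$.
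\end{itemize}
As $X_b$ has no embedded points, $r$ general sections of $\cG(m-l)$ give an injection $\cO(l)^r\rightarrow\cG(m)$. Hence
\[ h^0(X_b,\cL\otimes\cW)=q\,h^0(X_b,\cG(m))\geq qr\binom{l+d}{d}\geq\frac{R}{20^dd!}. \]
All these sections lift to $X_{Mb}$, because $H^1(X_b,\cL\otimes\cW)=0$. By the second vanishing statement and the Koszul resolution of $T_b\subset X_b$, restriction from $X_b$ to $T_b$ is injective on them.
\end{proof}

We now show that sections along the generic curve $\Gamma$ are enough to split the Brauer class.

\begin{proposition}\label{split}
Let $q$ be large. Suppose that there is an $a$-twisted line bundle $\cP$ on $\Gamma$ with
\[ H^0(\Gamma,\cP\otimes\cW^+)\neq0\quad\text{and}\quad H^0(\Gamma,\cP^{-1}\otimes\cW^-)\neq0. \]
Then $a'$ vanishes in $\Br(X_\Omega)$.
\end{proposition}

\begin{proof}
Let $T^{[q]}=\Phi^{-1}(T)$, which is cut out by the $q$th powers of the equations of $T$, and put $\Gamma^{[q]}=T^{[q]}_\Omega$. Let $\Omega'$ be the tensor product $F\otimes_F\Omega$, formed using the $q$-power map into the first factor. We view it as an $F$-algebra via that factor. It is an Artin local ring, and $x\otimes y\mapsto xy^q$ identifies its residue field with $\Omega$. We have
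\[ \Gamma':=\Gamma\times_{X,\Phi}X=T^{[q]}_F\otimes_F\Omega'. \]
Thus every vector bundle on $\Gamma'$ is a successive extension of copies of its restriction to $\Gamma^{[q]}$. Let $\cQ$ be the $a'$-twisted line bundle on $\Gamma^{[q]}$ obtained by pulling $\cP$ back to $\Gamma'$ and restricting. By the projection formula and our hypothesis, there are non-zero maps
\[ s:\cE\rightarrow\cQ(m),\qquad s':\cQ\rightarrow\cE(m) \]
on $\Gamma^{[q]}$.

We claim that $u=s's:\cE\rightarrow\cE(2m)$ is non-zero. Let $I$ be the ideal of $\Gamma$ in $\Gamma^{[q]}$, so that $I^j/I^{j+1}$ is a direct sum of copies of $\cO_\Gamma(-j)$. Let $i$ and $i'$ be the $I$-adic orders of $s$ and $s'$. Multiplying non-zero components of their leading terms gives a non-zero section of $\cEnd(\cE)(2m-i-i')$ on the integral curve $\Gamma$. So $i+i'-2m$ is bounded above in terms of $\cE$, and $i+i'<q$ for $q$ large. In degrees less than $q$, the algebra $\bigoplus_jI^j/I^{j+1}$ agrees locally with a polynomial ring over $\cO_\Gamma$. The product of the two leading terms is therefore non-zero, which proves the claim.

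Let $\cG$ be either $\cEnd(\cE)(2m)$ or $\cEnd(\wedge^2\cE)(4m)$. Since $4m-q\leq-q/5$, Serre duality and Serre vanishing give $H^i(X_\Omega,\cG(-jq))=0$ for $i<d$ and $j\geq1$, once $q$ is large. By the Koszul resolution, the restriction map
\[ H^0(X_\Omega,\cG)\rightarrow H^0(\Gamma^{[q]},\cG) \]
is bijective. So $u$ extends to $X_\Omega$. On $\Gamma^{[q]}$ it factors through a line bundle, so $\wedge^2u$ vanishes there, and hence on all of $X_\Omega$. The image of $u$ is thus an $a'$-twisted sheaf of generic rank one. It follows that $a'$ vanishes at the generic point of $X_\Omega$, and so in $\Br(X_\Omega)$.
\end{proof}

\section{Twisted line bundles of small height}\label{height}

The aim of this section is to construct the line bundle required by Proposition \ref{split}.

\begin{proposition}\label{key}
There is an integer constant $M$ with the following property. For every $a'\in A$ there is a number $q_0(a')$ such that $a'$ vanishes in $\Br(X_\Omega)$ whenever
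\begin{enumerate}
\item $a'=qa$ for some $a\in A$ and some power $q\geq q_0(a')$ of $p$, and
\item there is a small $a$-twisted line bundle $\cL$ on $X_{Mb}$.
\end{enumerate}
\end{proposition}

We choose one bundle $\cE$ for each $a'$, and take $q_0(a')$ large enough for the results of \S\ref{frob} to apply. For now $M$ is arbitrary, and we assume (1) and (2).

We first add to our fixed data. By semistable reduction, in the form proved in \cite{Liu}, there are a cover $B_0\rightarrow B$, a smooth projective surface $T_0$ semistable over $B_0$, and a $B_0$-morphism $T_0\rightarrow T\times_BB_0$ which is an isomorphism on generic fibres. We may assume that $T_0\rightarrow B_0$ has a section $\sigma$. Fix a point $b_0$ above $b$, a uniformiser $t$ at $b_0$, a very ample class $H_0$ on $T_0$, and an integer $g\geq1$ which is at least the genus of $\Gamma$.

Constants may depend on these choices. \emph{Constants, including those implied by the notation $O(\cdot)$, never depend on $M$, $a'$, $\cE$, $q$, $a$, $\cL$, or on the covers of $B_0$ chosen below.}

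Let $C\rightarrow B_0$ be a cover of degree $e$. For a closed point $u\in C$ we write $(\cO_u,\fm_u)$ for the completed local ring and $e_u$ for the ramification index over $B_0$. Let $\pi:T_C\rightarrow C$ be the minimal resolution of the normal surface $T_0\times_{B_0}C$. Let $\omega$ be its relative dualising sheaf and $\ff$ the class of a fibre. A node of $T_0$ gives an $A_{e_u-1}$-singularity above $u$, and we have the following standard facts.

\begin{enumerate}
\item[(a)] The surface $T_C$ is semistable over $C$, and its formation is functorial in $C$. The line bundle $\omega$ and the divisor $\sigma$ are pulled back from $T_0$. Both $\deg\mathbf R\pi_*\cO$ and the total number of nodes in the fibres are $e$ times their values for $T_0$.

\item[(b)] Let $\rho:T_C\rightarrow T\times_BC$ be the natural map. The map $\cO\rightarrow\rho_*\cO$ is injective, and its cokernel is the pull-back of the corresponding cokernel for $B_0$. Above $b_0$ it is therefore killed by $t^{c_0}$, for an integer constant $c_0$.

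\item[(c)] By the Hodge index theorem, $\|D\|=\sqrt{-D^2}$ is a seminorm on $\ff^\perp\subset\NS(T_C)_\R$, with $\|\ff\|=0$. Any numbers with sum zero occur as the degrees, on the components of a fibre, of an $\R$-divisor supported on that fibre. This divisor is unique modulo $\R\ff$.
\end{enumerate}

\begin{lemma}\label{congruence}
Let $u$ lie above $b_0$. Let $x,y:\Spec\cO_u\rightarrow T_0$ be $B_0$-morphisms which agree modulo $\fm_u^\nu$, where $\nu>e_u$. Then the corresponding sections of $T_C\otimes\cO_u$ agree modulo $\fm_u^{\nu-e_u}$.
\end{lemma}

\begin{proof}
This is clear unless $x$ passes through a node. At a node, choose formal coordinates $\xi,\zeta$ with $\xi\zeta=t$. Then $\xi(x)$ has some valuation $j$ with $0<j<e_u$, and $\xi(y)$ has the same valuation because $\nu>e_u$. Let $\varpi$ be a uniformiser of $\cO_u$. Both sections lie in the smooth chart of the resolution on which the unit $\xi/\varpi^j$ is a relative coordinate. Its values at $x$ and $y$ agree modulo $\fm_u^{\nu-j}$.
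\end{proof}

Next we describe $\cL$ along $T$ by a point of a fixed variety. Let $\delta\in\Q$ be the degree of $\cL$ on the fibre of $T_0$ above $b_0$. Since $\cL$ is small, $\delta=O(1)$.

By Tsen's theorem there is an $a$-twisted line bundle on $\Gamma$. It extends to the regular surface $T_{B_1}$ for some cover $B_1\rightarrow B_0$. Comparing it with $\cL$ on a fibre above $b_0$, we see that its degree lies in $\delta+\Z$. We twist by a multiple of $\sigma$ to make the degree equal to $\delta$. The group $\Pic^0(\Gamma)$ is divisible. So, after enlarging $B_1$, we obtain an $a$-twisted line bundle $\cP_0$ on $T_{B_1}$ such that $\cP_0^{\otimes n}(-n\delta\sigma)$ is trivial on the generic fibre for some $n\geq1$. Thus
\begin{equation}\label{vertical}
c_1(\cP_0)-\delta\sigma\ \text{ is the class of a vertical $\Q$-divisor.}
\end{equation}

Let $w\in B_1$ lie above $b_0$. Line bundles on curves are unobstructed. By Grothendieck's existence theorem, applied to $\cL\otimes\cP_0^{-1}$, there is therefore an $a$-twisted line bundle $\cL_w$ on $T_{B_1}\otimes\cO_w$ which agrees with $\cL$ modulo $t^M$. On the generic fibre, $\cL_w\otimes\cP_0^{-1}(g\sigma)$ has degree $g$, so it has a non-zero section. We enlarge $B_1$ once more, and pull everything back, so that the zeros of these sections become rational. This is possible by Krasner's lemma and extraction of $p$th roots. We now have points $x_{w,1},\dots,x_{w,g}\in T_0(\cO_w)$ such that
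\begin{equation}\label{local}
\cL_w\cong\cP_0\Big(\sum_i(x_{w,i}-\sigma)\Big)\quad\text{on the generic fibre of }T_{B_1}\otimes\cO_w.
\end{equation}

Let $Y_0$ be the $g$-fold fibre power of $T_0$ over $B_0$, with the very ample class $\Theta=\sum_i\mathrm{pr}_i^*H_0$. The number $\Delta=\Theta^{g+1}$ is a constant. Put $Y=Y_0\times_{B_0}B_1$, an integral Cohen--Macaulay variety of dimension $g+1$. Let $Z\subset Y$ be the union over $w$ of the sections $(x_{w,i})_i$, reduced modulo $t^M$. This is a finite subscheme of length $M\deg(B_1/B_0)$.

Given a cover $C\rightarrow B_1$ and a $B_1$-morphism $y=(y_1,\dots,y_g):C\rightarrow Y$, we write
\[ h=\deg y^*\Theta,\qquad y^{-1}(Z)=\sum_u\kappa_u\,u,\qquad \kappa=\sum_u\kappa_u. \]
Thus $h$ is the height of $y$ and $\kappa$ is its contact with $Z$. If $u$ lies above $w$, then $\kappa_u\leq Me_u$, and $y_i$ agrees with $x_{w,i}$ modulo $\fm_u^{\kappa_u}$. As before $e=\deg(C/B_0)$. Since $H_0$ is ample, $e=O(h)$.

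\begin{lemma}\label{seshadri}
If $0<\epsilon\leq1$ and $\epsilon^{g+1}M>\Delta$, then there is a pair $(C,y)$ with $h<\epsilon\kappa$.
\end{lemma}

\begin{proof}
Blow up $Z$, and let $E$ be the exceptional divisor. In a Cohen--Macaulay local ring the multiplicity of an ideal of finite colength is at least its colength. Hence
\[ (\Theta-\epsilon E)^{g+1}\leq\deg(B_1/B_0)\,(\Delta-\epsilon^{g+1}M)<0. \]
By Kleiman's theorem $\Theta-\epsilon E$ is not nef, so it has negative degree on some integral curve.

Embed $Y$ in $\PP^N\times B_1$ using $\Theta$. Above each $w$, the subscheme $Z$ is cut out by $t^M$ and by linear forms. Therefore $\Theta-E$ is nef relative to $B_1$, and so is $\Theta-\epsilon E$. Our curve must thus dominate $B_1$. Let $C$ be its normalisation. The degree of $\Theta-\epsilon E$ on $C$ is $h-\epsilon\kappa$.
\end{proof}

It remains to prove an inequality in the opposite direction. Let $(C,y)$ be any pair as above, and call a point $u\in C$ \emph{good} if $\kappa_u>e_u$.

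\begin{lemma}\label{model}
There is an $a$-twisted line bundle $\cP$ on $T_C$ such that:
\begin{enumerate}
\item at each good point $u$, it is isomorphic to the pull-back of $\cL$ modulo $\fm_u^{\kappa_u-e_u}$;
\item the class $P=c_1(\cP)-\delta\sigma$ lies in $\ff^\perp$, and satisfies $|P\cdot\sigma|\leq1$ and $\|P\|^2=O(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
View the $y_i$ as sections of $T_C$, and put $D=\sum_i(y_i-\sigma)$. By adjunction,
\[ \|y_i-\sigma\|^2=\omega\cdot y_i+\omega\cdot\sigma+2\sigma\cdot y_i. \]
The classes $\omega$ and $\sigma$ come from $T_0$, where $H_0$ is ample. So $\|D\|^2=O(h)$.

We will take $\cP=\cP_0(D+\sum_uV_u)$, where $V_u$ is a divisor supported on the fibre above $u$. By \eqref{vertical} we then have $P=D+\sum_u\Psi_u$. Here $\Psi_u$ is a $\Q$-divisor on that fibre, which we can change by any integral divisor.

Suppose that $u$ is not good. Choose $V_u$ so that the coefficients of $\Psi_u$ lie in $[0,1)$. The number $\|\Psi_u\|^2$ is the sum, over the nodes of the fibre, of the squared difference of the coefficients on the two branches. By (a), the sum of $\|\Psi_u\|^2$ over all such $u$ is $O(e)$.

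Suppose that $u$ is good, and lies above $w$. Consider the twisted line bundle $\cL_w(\sum_i(y_i-x_{w,i}))$ on $T_C\otimes\cO_u$. By \eqref{local} it has the same generic fibre as $\cP_0(D)$. It is therefore isomorphic to $\cP_0(D+V_u)$ for some $V_u$, and this is our choice. Lemma \ref{congruence} gives (1).

To estimate $\Psi_u$ at the good points, let $D_u$ be a divisor on the fibre above $u$ with the same degrees as $D$ on its components. Similarly, let $\Xi$ be a divisor on the fibre of $T_0$ above $b_0$ with the same degrees as $c_1(\cL)-\delta\sigma$. Since $\cL$ is small, $\|\Xi\|=O(1)$. Write $\sum_u\Xi_u$ for its pull-back to $T_C$, so that $\sum_u\|\Xi_u\|^2=O(e)$. By (1) and (c), we have $\Psi_u\equiv\Xi_u-D_u$ modulo $\R\ff$. Hence
\[ P\equiv\Big(D-\sum_{u\text{ good}}D_u\Big)+\sum_{u\text{ good}}\Xi_u+\sum_{u\text{ not good}}\Psi_u\pmod{\R\ff}. \]
The first term is an orthogonal projection of $D$, so its seminorm is at most $\|D\|$. Distinct fibres are orthogonal, so the other two terms have seminorm $O(\sqrt e)$. Thus $\|P\|^2=O(h)$.

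Finally, twisting by a line bundle on $C$ changes neither (1) nor $\|P\|$, and allows us to arrange that $|P\cdot\sigma|\leq1$.
\end{proof}

\begin{lemma}\label{liouville}
Let $\cP$ be as in Lemma \ref{model}. If $H^0(\Gamma,\cP\otimes\cW^+)=0$ or $H^0(\Gamma,\cP^{-1}\otimes\cW^-)=0$, then $\kappa=O(h)$.
\end{lemma}

\begin{proof}
The two cases are symmetric, so we treat the first. Put $\cW=\cW^+$, and let $\cV=\cP\otimes\cW$, an ordinary vector bundle of rank $R$ on $T_C$. By assumption $\pi_*\cV=0$. We will bound the length $\tau$ of the torsion subsheaf of $\mathbf R^1\pi_*\cV$ in two ways.

For the lower bound, let $u$ be good and put $\lambda=\kappa_u-e_u$. Since $\pi_*\cV=0$, the $\fm_u^\lambda$-torsion in $\mathbf R^1\pi_*\cV$ is $H^0(T_C\otimes\cO_u/\fm_u^\lambda,\cV)$. Take $n\geq R/(20^dd!)$ sections as in Lemma \ref{sections}. By Lemma \ref{model}(1) they give maps
\[ (\cO_u/\fm_u^\lambda)^n\rightarrow H^0\big(T\times_B\Spec(\cO_u/\fm_u^\lambda),\cL\otimes\cW\big)\rightarrow H^0\big(T_C\otimes\cO_u/\fm_u^\lambda,\cV\big). \]
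The first is injective, because $T$ is flat over $B$ and the sections are independent on $T_b$. By (b), the kernel of the second is killed by $t^{c_0}$. So the image of the composite has length at least $n(\lambda-c_0e_u)$. At the points above $b_0$ which are not good we have $\kappa_u-(c_0+1)e_u\leq0$. Summing over $u$ therefore gives
\begin{equation}\label{lower}
\tau\geq n\big(\kappa-(c_0+1)e\big).
\end{equation}

For the upper bound, put $\cU_j=\pi_*(\cV^\vee\otimes\omega(-j\sigma))$. By relative duality $\cU_0$ is the dual of $\mathbf R^1\pi_*\cV$, so
\[ \tau=\deg\cU_0-\deg\mathbf R\pi_*\cV. \]
Lemma \ref{bounded}(2) bounds the degrees of line subbundles of $\cV^\vee$ on $\Gamma$ by a constant. So $\cU_j=0$ once $j$ exceeds a constant. The quotient $\cU_j/\cU_{j+1}$ embeds in $\sigma^*(\cV^\vee\otimes\omega^{j+1})$. It thus has rank at most $R$ and, by Lemma \ref{bounded}(2) again, slope at most
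\[ \big(cH-\delta\sigma-P+(j+1)\omega\big)\cdot\sigma=O(e). \]
Hence $\deg\cU_0\leq O(Re)$.

Next, Riemann--Roch gives
\[ \deg\mathbf R\pi_*\cV=\ch_2(\cV)-\tfrac12c_1(\cV)\cdot\omega+R\deg\mathbf R\pi_*\cO. \]
Substitute $\ch(\cV)=\ch(\cW)\exp(\delta\sigma+P)$. By Lemma \ref{bounded}(1) and (a) we find
\[ \frac{\deg\mathbf R\pi_*\cV}{R}=-\tfrac12\|P\|^2+\Lambda\cdot P+O(e),\qquad \Lambda=\frac{c_1(\cW)}{R}+\delta\sigma-\frac\omega2. \]
The class $\Lambda$ is pulled back from a fixed bounded subset of $\NS(T_0)_\R$. So $\Lambda=\mu\sigma+\Lambda'$, with $\mu=O(1)$, $\Lambda'\in\ff^\perp$ and $\|\Lambda'\|^2=O(e)$. The Cauchy--Schwarz inequality and Lemma \ref{model}(2) now give $\deg\mathbf R\pi_*\cV=O(Rh)$.

We conclude that $\tau=O(Rh)$. Together with \eqref{lower}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $c_*\geq1$ be a constant such that the conclusion of Lemma \ref{liouville} reads $\kappa\leq c_*h$. It does not depend on $M$, so we may choose $M>c_*^{g+1}\Delta$. Lemma \ref{seshadri}, with $\epsilon=1/c_*$, gives a pair $(C,y)$ with $\kappa>c_*h$. For the corresponding $\cP$, both groups in Lemma \ref{liouville} must then be non-zero. Now apply Proposition \ref{split}.
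\end{proof}

\section{A variational theorem for Brauer groups}\label{var}

We now remove the smallness hypothesis by a compactness argument.

\begin{proposition}\label{curve}
In the situation of \S\ref{frob}, the image of $\ker(\Br(X)\rightarrow\Br(X_b))$ in $\Br(X_\Omega)$ has finite exponent.
\end{proposition}

\begin{proof}
Let $A_b$ be the kernel of $A\rightarrow\Br(X_b)$, and let $\mathrm{res}:A_b\rightarrow\Br(X_\Omega)$ be the restriction map. We must bound the exponent of its image.

Let $N^1$ be the group of line bundles on $X_b$ modulo numerical equivalence, which is free of finite rank. Each $a\in A_b$ admits a twisted line bundle $\cL$ on $X_b$, unique up to an ordinary line bundle. So $a\mapsto c_1(\cL)$ defines a homomorphism to a compact torus,
\[ \theta:A_b\rightarrow N^1\otimes\R/\Z. \]
Take $M$ as in Proposition \ref{key}, and choose $\nu$ with $p^\nu\geq M$. Let $U$ be the image in the torus of the set of $x\in N^1_\R$ for which both $\frac1{10}H\pm p^\nu x$ are nef. It is a neighbourhood of zero.

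If $\theta(a)\in U$, we can choose $\cL$ so that its pull-back by the $p^\nu$-power Frobenius is a small $p^\nu a$-twisted line bundle on $X_{p^\nu b}$. Proposition \ref{key} then shows that
\begin{equation}\label{star}
\theta(a)\in U,\quad a'=qp^\nu a,\quad q\geq q_0(a')\quad\Longrightarrow\quad\mathrm{res}(a')=0.
\end{equation}
Cover the torus by finitely many sets $U_1,\dots,U_N$ with $U_i-U_i\subset U$.

Suppose that $a$ has order $n$ prime to $p$ and that $\theta(a)\in U$. There are arbitrarily large $q$ with $qp^\nu\equiv1$ modulo $n$. So \eqref{star}, with $a'=a$, gives $\mathrm{res}(a)=0$. On the prime-to-$p$ part of $A_b$, the map $\mathrm{res}$ is therefore constant on each $\theta^{-1}(U_i)$, and takes at most $N$ values.

For the $p$-primary part it suffices, by Lemma \ref{cofinite}, to show that $\mathrm{res}$ kills every subgroup $G\cong\Q_p/\Z_p$ of $A_b$. Some $\theta^{-1}(U_i)$ contains infinitely many elements of $G$. Taking differences, we find elements $a\in G$ of arbitrarily large order $p^n$ with $\theta(a)\in U$. Fix $j\geq1$, and take $n$ so large that $q=p^{n-j-\nu}$ is an integer exceeding $q_0(a')$ for each of the finitely many generators $a'$ of $G[p^j]$. Then $qp^\nu a$ is one of these generators. By \eqref{star}, $\mathrm{res}$ kills $G[p^j]$.
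\end{proof}

We state the general result without any smoothness assumption, so that it can be applied to alterations.

\begin{theorem}\label{brauer}
Let $X\rightarrow S$ be a morphism of projective schemes over $k$, with $S$ integral, and let $s\in S(k)$. Let $\Omega$ be an algebraic closure of $k(S)$, and let $V$ be an irreducible component of $X_\Omega$ with its reduced structure. Then the image of
\[ \ker\big(\Br(X)\rightarrow\Br(X_s)\big) \]
in $\Br(\Omega(V))$ has finite exponent. In particular, if $X_\Omega$ is smooth, then its image in $\Br(X_\Omega)$ has finite exponent.
\end{theorem}

\begin{proof}
We may assume that $\dim S>0$. Let $k'$ be an algebraically closed field containing $k(S)$, so that the generic point of $S$ gives a point $\xi\in S(k')$. Choose a smooth, projective, connected curve $B$ over $k'$, and a map $B\rightarrow S_{k'}$ whose image contains $s$ and $\xi$. The generic point of $B$ maps to the generic point of $S$. So we can embed $\Omega$ over $k(S)$ in an algebraic closure $\Omega_1$ of $k'(B)$. Since $\Omega$ is algebraically closed, the usual specialisation argument shows that $\Br(\Omega(V))\rightarrow\Br(\Omega_1(V))$ is injective.

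After replacing $B$ by a cover, $V_{\Omega_1}$ is the geometric generic fibre of an integral closed subscheme $X_1\subset X\times_SB$. By \cite[Theorem 3.5]{IT} there are projective alterations $X'\rightarrow X_1$ and $B'\rightarrow B$ with regular sources, and a compatible map $X'\rightarrow B'$ which is log smooth for suitable strict normal crossings divisors. Its generic fibre is then smooth. Passing to the Stein factorisation, we may assume that the geometric generic fibre $V'$ is connected. The field $\Omega_1(V')$ is a finite extension of $\Omega_1(V)$.

Choose $b\in B'(k')$ above $s$. A class which vanishes on $X_s$ pulls back to a class on $X'$ which vanishes on $X'_b$. Such classes have bounded order in $\Br(V')$, by Proposition \ref{curve} if $\dim V'\geq2$, and by Tsen's theorem otherwise. Hence they have bounded order in $\Br(\Omega_1(V))$.
\end{proof}

To return from Brauer classes to line bundles we will use the following standard observation.

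\begin{lemma}\label{descent}
Let $X$ be a smooth, projective, geometrically connected variety over a field $F$ with algebraic closure $\Omega$. Let $\alpha\in H^2(X_\Omega,\Q_\ell(1))$ be fixed by $\mathrm{Aut}(\Omega/F)$ and vanish in $V_\ell\Br(X_\Omega)$. Then $\alpha$ comes from $\Pic(X)_{\Q_\ell}$.
\end{lemma}

\begin{proof}
The class $\alpha$ lies in $\NS(X_\Omega)_{\Q_\ell}$, so it comes from $\Pic(X_{F'})_{\Q_\ell}$ for some finite normal extension $F'/F$. Take the norm and divide by $[F':F]$.
\end{proof}

\section{The Tate conjecture over function fields}\label{glob}

From now on $k$ is finite, with algebraic closure $\bar k$. A smooth projective variety $Y$ over a finitely generated field $F$ \emph{satisfies the Tate conjecture for divisors} if
\[ \Pic(Y)_{\Q_\ell}\rightarrow H^2(Y_{\bar F},\Q_\ell(1))^{G_F} \]
is surjective for every $\ell\neq p$. If $F$ is finite, this implies that $\Br(Y)[\ell^\infty]$ is finite, and that the eigenvalue $1$ of Frobenius on $H^2(Y_{\bar F},\Q_\ell(1))$ is semisimple \cite[Theorem 2.9, Proposition 4.3]{Tat94}.

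We first compare a singular fibre with its components.

\begin{lemma}\label{glue}
Let $Z'\rightarrow Z$ be a surjective morphism of projective $k$-schemes. Then $V_\ell\Br(Z)\rightarrow V_\ell\Br(Z')$ is injective for $\ell\neq p$. The same holds for $\ell=p$ if $Z$ is a reduced strict normal crossings divisor in a smooth variety and $Z'$ is the disjoint union of its components.
\end{lemma}

\begin{proof}
A projective $k$-scheme has a finite group of units and a finitely generated Picard group.

By \cite[Theorem 4.1]{BS}, line bundles on perfect schemes satisfy descent for the $v$-topology, in which proper surjections are covers. So $H^i_{\text{\'et}}(-,\Gm)[1/p]$ maps to the $v$-cohomology of the perfection bijectively for $i\leq1$ and injectively for $i=2$. Consider the \v Cech spectral sequence of $Z'\rightarrow Z$. It shows that, after inverting $p$, the kernel of $\Br(Z)\rightarrow\Br(Z')$ is built from subquotients of $\Pic(Z'\times_ZZ')$ and $\Gm(Z'\times_ZZ'\times_ZZ')$. This kernel is therefore a finitely generated $\Z[1/p]$-module, and its $\ell$-adic Tate module vanishes.

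In the normal crossings case, with components $Z_i$, we use instead the resolution
\[ 1\rightarrow\cO_Z^*\rightarrow\prod_i\cO_{Z_i}^*\rightarrow\prod_{i<j}\cO_{Z_i\cap Z_j}^*\rightarrow\cdots. \]
It shows in the same way that the kernel is a finitely generated abelian group.
\end{proof}

Let $f:\cX\rightarrow S$ be a projective morphism of smooth, geometrically connected $k$-varieties. Put $F=k(S)$, with algebraic closure $\Omega$, and assume that the generic fibre $X/F$ is smooth and geometrically connected. Let $s\in S$ be a closed point.

For our purposes $S$ may be replaced by an affine neighbourhood of $s$. We can then extend $f$ to a morphism $\overline\cX\rightarrow\overline S$ of integral projective varieties. By \cite[Theorem 4.1]{dJ} there is an alteration $\cY\rightarrow\overline\cX$ with $\cY$ smooth and projective. Write $\cY_S$ for the inverse image of $S$.

\begin{lemma}\label{open}
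Let $\ell$ be any prime, and let $\gamma\in V_\ell\Br(\cX_{\bar k})$ vanish on $(\cX_s)_{\bar k}$. If the pull-back of $\gamma$ to $(\cY_S)_{\bar k}$ extends to $\cY_{\bar k}$, then $\gamma$ vanishes in $V_\ell\Br(X_\Omega)$.
\end{lemma}

\begin{proof}
A non-zero multiple of the extension lies in $T_\ell\Br(\cY_{\bar k})$. Since Tate modules are torsion free, all of its terms vanish on $(\cY_s)_{\bar k}$. Let $V$ be a component of $\cY_\Omega$ dominating $X_\Omega$. A group of finite exponent has trivial Tate module, so Theorem \ref{brauer} shows that $\gamma$ vanishes in $V_\ell\Br(\Omega(V))$. Finally, the kernel of $\Br(X_\Omega)\rightarrow\Br(\Omega(V))$ has finite exponent.
\end{proof}

\begin{theorem}\label{tate}
Suppose that there is a surjective morphism $Z'\rightarrow\cX_s$, where $Z'$ is a smooth projective $k$-variety, possibly disconnected, which satisfies the Tate conjecture for divisors. Then $X$ satisfies the Tate conjecture for divisors.
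\end{theorem}

\begin{proof}
Fix $\ell\neq p$. For a $k$-variety $Y$, let $\mathsf H(Y)$ be the generalised eigenspace of Frobenius on $H^2(Y_{\bar k},\Q_\ell(1))$ for the eigenvalue $1$. We use two consequences of the theory of weights \cite{Del80}.
\begin{enumerate}
\item If $Y'\rightarrow Y$ is a surjection of projective schemes, then $\mathsf H(Y)\rightarrow\mathsf H(Y')$ is injective. Indeed, by cohomological descent the kernel on $H^2(\Q_\ell)$ has weights at most $1$.
\item If $Y'$ is a dense open subset of a smooth variety $Y$, then $\mathsf H(Y)\rightarrow\mathsf H(Y')$ is surjective. Indeed, the cokernel on $H^2(\Q_\ell)$ embeds in $H^3$ with supports in $Y\setminus Y'$, which has weights at least $3$.
\end{enumerate}

Put $Z=\cX_s$. By (1) and our hypothesis, Frobenius acts trivially on $\mathsf H(Z)$. So every element of $\mathsf H(Z)$ comes from $H^2(Z,\Q_\ell(1))$, by the Hochschild--Serre spectral sequence. Lemma \ref{glue} gives $V_\ell\Br(Z)=0$. Hence $\mathsf H(Z)$ is spanned by Chern classes.

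Now let $\alpha\in H^2(X_\Omega,\Q_\ell(1))^{G_F}$, and let $U\subset S$ be a dense open set over which $f$ is smooth. Then $\alpha$ is a Frobenius invariant section of $\mathbf R^2f_*\Q_\ell(1)$ on $U_{\bar k}$. The Leray spectral sequence degenerates over $U_{\bar k}$ \cite{Del68,Del80}, so $\alpha$ comes from $\mathsf H(\cX_U)$. By (2) it comes from some $\tilde\alpha\in\mathsf H(\cX)$.

By (2) again, the pull-back of $\tilde\alpha$ to $\cY_S$ extends to $\cY$. Its restriction to $Z$ is a combination of Chern classes. So Lemma \ref{open} applies to the image of $\tilde\alpha$ in $V_\ell\Br(\cX_{\bar k})$, and we conclude by Lemma \ref{descent}.
\end{proof}

\section{Lefschetz $(1,1)$ theorems with $\Q_p$-coefficients}\label{padic}

We now turn to the question considered in \cite[\S6]{LP}. Put $K=W(k)[1/p]$. For a smooth $k$-variety $Y$, the logarithmic de Rham--Witt sheaves give a natural map
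\begin{equation}\label{compare}
H^2(Y,\Q_p(1))\rightarrow H^2_\cris(Y/K)^{\varphi=p}.
\end{equation}
It is surjective, and it is bijective when $Y$ is projective \cite[Proposition 3.2]{Mor}. The same holds over an algebraically closed field.

To handle a base which is not proper we use a theorem of Li and Qin \cite[Theorem 1.2]{LQ}, which is needed nowhere else. Keep the notation of \S\ref{glob}, and let $\Br_{\mathrm{nr}}\subset\Br(\cX)$ be the unramified Brauer group of the function field of $\cX$. Their theorem says that the cokernel of $\Br_{\mathrm{nr}}\rightarrow\Br(X_{F^{\mathrm{sep}}})^{G_F}$ has finite exponent.

By purity, $\Br_{\mathrm{nr}}$ maps to $\Br(\cY)$, with kernel of finite exponent. The group $\Br(\cY)[p]$ is finite, since $k$ is. So $\Br_{\mathrm{nr}}[p^\infty]$ is of cofinite type up to a group of finite exponent, and hence
\begin{equation}\label{unramified}
V_p\Br_{\mathrm{nr}}\rightarrow V_p\big(\Br(X_{F^{\mathrm{sep}}})^{G_F}\big)\quad\text{is surjective.}
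\end{equation}

\begin{theorem}\label{qp}
Assume that $f:\cX\rightarrow S$ is smooth, and let $L\in\Pic(\cX_s)_{\Q_p}$. The following conditions on $c_1(L)\in H^2_\cris(\cX_s/K)$ are equivalent.
\begin{enumerate}
\item It is the restriction of the Chern class of an element of $\Pic(\cX)_{\Q_p}$.
\item It extends to a section of $H^0_\cris(S,\mathbf R^2f_*\cO_{\cX/K})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (1) implies (2). For the converse we first make an observation. Suppose that $\alpha\in H^2(\cX,\Q_p(1))$ vanishes in $V_p\Br(X_\Omega)$. Then $\alpha|_{\cX_s}$ comes from $\Pic(\cX)_{\Q_p}$. Indeed, by Lemma \ref{descent} and the smoothness of $\cX$, there is an $L'\in\Pic(\cX)_{\Q_p}$ such that $\alpha-c_1(L')$ vanishes on $X_\Omega$. The corresponding section of the convergent isocrystal $\mathbf R^2f_*\cO_{\cX/K}$ vanishes at the geometric generic point. It therefore vanishes everywhere, and in particular at $s$.

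Now assume (2). By Morrow's theorem of the fixed part \cite[Theorem 2.1]{Mor}, the class $c_1(L)$ lifts to $H^2_\cris(\cX/K)^{\varphi=p}$. By \eqref{compare} it lifts to some $\alpha\in H^2(\cX,\Q_p(1))$. By \eqref{unramified} there is a $\gamma\in V_p\Br_{\mathrm{nr}}$ with the same image as $\alpha$ in $V_p\Br(X_\Omega)$. Lift $\gamma$ to $\alpha'\in H^2(\cX,\Q_p(1))$.

The observation applies to $\alpha-\alpha'$, and shows that $\alpha'|_{\cX_s}$ is a combination of Chern classes. So $\gamma$ vanishes on $\cX_s$. Being unramified, it extends to $\cY$. By Lemma \ref{open} it vanishes in $V_p\Br(X_\Omega)$. Hence the observation applies to $\alpha$ itself, which gives (1).
\end{proof}

In the semistable case only the restrictions to the components of the special fibre matter.

\begin{theorem}\label{qpss}
Let $\cX$ be a smooth, projective, geometrically connected $k$-variety. Let $\cX\rightarrow\mathcal C$ be a morphism onto a smooth projective curve, with smooth, geometrically connected generic fibre $X$. Let $v$ be a closed point whose fibre is a reduced strict normal crossings divisor, with components $Z_i$. Suppose that $\alpha\in H^2_\cris(\cX/K)^{\varphi=p}$ restricts to an element of $\Pic(Z_i)_{\Q_p}$ for each $i$. Then the image of $\alpha$ in the crystalline cohomology of the geometric generic fibre comes from $\Pic(X)_{\Q_p}$.
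\end{theorem}

\begin{proof}
Use \eqref{compare} to view $\alpha$ in $H^2(\cX,\Q_p(1))$. Its image in $V_p\Br(\cX)$ vanishes on each $Z_i$, and hence on $\cX_v$ by Lemma \ref{glue}. By Theorem \ref{brauer}, applied over $\bar k$, it vanishes on the geometric generic fibre. Now use Lemma \ref{descent}.
\end{proof}

\begin{remark}
These results are consistent with the counter-example of \cite[\S6]{LP}, where the class is only given over $k[[t]]$. Our argument needs it on a complete family, because Lemmas \ref{seshadri} and \ref{liouville} compare degrees on complete curves.
\end{remark}

\section{Examples}\label{examples}

We end with some cases in which Theorem \ref{tate} applies. Let $F$ be a global function field, let $v$ be a place of $F$, and let $X/F$ be smooth, projective and geometrically connected. Say that $X$ is \emph{totally degenerate} at $v$ if it has a regular, flat, projective model over the local ring at $v$ with the following property: each reduced component of the special fibre is smooth, and its second geometric $\ell$-adic cohomology is spanned by divisor classes. Smooth rational components satisfy this condition.

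\begin{corollary}\label{degenerate}
If $X$ is totally degenerate at one place, then it satisfies the Tate conjecture for divisors.
\end{corollary}

\begin{proof}
Spread the model out to a smooth variety over an open curve containing $v$. Apply Theorem \ref{tate}, with $Z'$ the disjoint union of the components of the special fibre.
\end{proof}

\begin{corollary}\label{surfaces}
Let $G\in k[t][x_0,\dots,x_3]$ be homogeneous of degree $n$ in the $x_i$. The following surfaces over $k(t)$ satisfy the Tate conjecture for divisors.
\begin{enumerate}
\item The surface $x_0^n+x_1^n+x_2^n+x_3^n=tG$, provided that $p\nmid n$.
\item The surface $\lambda_1\cdots\lambda_n=tG$, provided that the linear forms $\lambda_i$ over $k$ and the form $G|_{t=0}$ define smooth surfaces crossing normally in $\PP^3_k$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1) the given model is smooth near $t=0$. Its special fibre is a Fermat surface, which is dominated by a product of curves \cite{SK}. It therefore satisfies the conjecture \cite{Tat66,Tat94}, and Theorem \ref{tate} applies.

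In (2) the model is semistable along $t=0$, apart from ordinary double points $xy=tz$. Blowing these up gives a regular model. The components of its special fibre are blown-up planes and smooth quadrics, so Corollary \ref{degenerate} applies.
\end{proof}

No genericity is required of $G$ in (1), or of its terms of positive degree in $t$ in (2). The monodromy may thus be small and the space of Tate classes large. Our last application is over the finite field itself.

\begin{corollary}
Let $Y$ be a smooth, projective, geometrically connected $k$-variety of dimension at least $3$, and let $D\subset Y$ be an effective ample divisor. Suppose that the support of $D$ is the image of a smooth projective variety satisfying the Tate conjecture for divisors. Then $Y$ satisfies the Tate conjecture for divisors.
\end{corollary}

\begin{proof}
Choose $n$ such that $nD$ is very ample, and let $\cX\rightarrow S=|nD|$ be the universal divisor. The variety $\cX$ is a projective bundle over $Y$, so it is smooth. By Bertini's theorem the generic fibre $X$ is smooth and geometrically connected. One closed fibre is $nD$, so $X$ satisfies the conjecture by Theorem \ref{tate}.

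Since $\Pic(\cX)$ is generated by $\Pic(Y)$ and $\Pic(S)$, the map $\Pic(Y)\rightarrow\Pic(X)$ is surjective. Thus every Tate class on $Y$ agrees on $X_\Omega$ with an element of $\Pic(Y)_{\Q_\ell}$. As $\dim X\geq2$, the weak Lefschetz theorem shows that the two agree on $Y_{\bar k}$.
\end{proof}

\end{document}
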